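\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fact}[1]{\medskip\noindent{\bf Fact #1.}}

\begin{document}

\title{Which power series count conjugacy classes?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the conjugacy growth series of the nontrivial finitely presented groups. They are exactly the series $1+c_1z+c_2z^2+\cdots$ with non-negative integer coefficients, $c_1\ge1$, and positive radius of convergence, whose coefficients can be computably approximated from above. Without the last condition we get exactly the series of finitely generated groups. With computable coefficients we get exactly the series of finitely presented groups with solvable conjugacy problem. Every coefficient is prescribed, and the groups can be taken torsion-free and simple.
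\end{abstract}

\maketitle

\section*{Introduction}

The conjugacy growth series of a group counts conjugacy classes by the length of their shortest representatives. Rivin \cite{rivin} computed it for free groups, found that it is not rational, and conjectured that the same holds for all non-elementary hyperbolic groups. Behind this lies the question of what kind of function the series of a finitely presented group can be. In this paper we answer that question: the only restrictions are the ones visible from the definition (Theorem \ref{main}). The closest earlier result, due to Hull and Osin \cite{HO}, prescribes the conjugacy growth of a finitely \emph{generated} group up to a linear change of scale. Our groups are finitely presented, and their series are prescribed exactly.

The groups of Ivanov \cite[Theorem 41.2]{Ol}, Osin \cite{Osin} and Hull--Osin are obtained by adding relators one at a time and passing to the limit, which does not give a finite presentation. We place inside the group a machine, built from Higman's embedding theorem, which can impose relations on the whole group, including relations on its own generators. By Kleene's recursion theorem the machine can be made to run the construction itself.

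The paper is arranged as follows. Section \ref{count} states the results, and Section \ref{facts} collects what we need about relative presentations. In Section \ref{model} we describe the machine, and the square relators through which it acts. Section \ref{attach} contains a curvature count, which is used in Section \ref{limits} to show that using the machine collapses nothing. In Section \ref{words} we keep an exponentially large family of words shortest in their conjugacy classes; this is what makes the coefficients exact. Section \ref{final} assembles the proof.

Several ingredients are borrowed. The machine combines Higman's rope trick \cite{Hig} with Mihailova's fibre product. The count of Section \ref{attach} is in the spirit of graphical small cancellation \cite{Gru} and of Gersten--Stallings angles. That hyperbolicity can be certified by a finite check goes back to Gromov and Papasoglu \cite{Pap}, and the tracking argument of Section \ref{words} resembles Sisto's \cite{Sisto}. Other exotic finitely presented groups were announced recently in \cite{OA1,OA2}; we do not use them.

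\section{Counting conjugacy classes}\label{count}

Let $G$ be a nontrivial group with a finite generating set $S$. Let $c_n$ be the number of conjugacy classes whose shortest representative, as a word in $S^{\pm1}$, has length $n$. The \emph{conjugacy growth series} is $\sum c_nz^n$.

\fact{1} The series is transcendental for non-elementary hyperbolic groups \cite{AC}, and rational for virtually abelian groups \cite{Ev}.

\fact{2} Every non-decreasing function of at most exponential growth is equivalent, under linear rescaling, to $n\mapsto c_0+\dots+c_n$ for some finitely generated group \cite{HO}.

\medskip
Clearly, for some integer $C$,
\begin{equation}\label{obvious}
c_0=1,\qquad c_1\ge1,\qquad c_n\le C^n.
\end{equation}
Also, $c_n$ is the number of words of length $n$ which are not conjugate to any word earlier in the shortlex order. So if the conjugacy problem is solvable, then $(c_n)$ is computable. If $G$ is finitely presented, then $(c_n)$ is \emph{upper semicomputable}: the set $\{(n,j): j>c_n\}$ is recursively enumerable. There are no other restrictions.

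\begin{theorem}\label{main}
Let $(c_n)$ be non-negative integers satisfying \eqref{obvious}. Then $\sum c_nz^n$ is the conjugacy growth series, for a suitable finite generating set,
\begin{enumerate}
\item[(a)] of a finitely generated group;
\item[(b)] of a finitely presented group, if and only if $(c_n)$ is upper semicomputable;
\item[(c)] of a finitely presented group with solvable conjugacy problem, if and only if $(c_n)$ is computable.
\end{enumerate}
In each case the group can be taken torsion-free and simple.
\end{theorem}

\begin{corollary}
Every rational, algebraic or D-finite series with non-negative integer coefficients satisfying \eqref{obvious} is the conjugacy growth series of an infinite finitely presented simple group.
\end{corollary}

Indeed, such coefficients are computable. In particular, the transcendence conjectured in \cite{CEH} for finitely presented groups which are not virtually abelian cannot be repaired by excluding a smaller class of such series.

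\begin{corollary}
Every computable non-decreasing function of at most exponential growth is equivalent to the conjugacy growth function of a finitely presented group.
\end{corollary}

\section{Some facts about relative presentations}\label{facts}

Let $K$ be a group and $T$ a finite set. For $w\in K*F(T)$ let $|w|$ be the number of $T$-letters in $w$. Let $G$ be the quotient of $K*F(T)$ by a possibly infinite set of relators on which $|\cdot|$ is bounded. The \emph{area} of a word trivial in $G$ is the least number of conjugates of relators and their inverses needed to write it. The presentation is \emph{linear} if $\operatorname{area}(w)\le\delta|w|$ for some $\delta$. In that case $K$ embeds in $G$, and the Cayley graph $\Gamma$ of $G$ with respect to $K\cup T$ is hyperbolic. Write $d$ for its metric and $|g|$ for the least $|w|$ with $w$ representing $g$, so that $|g|\le d(1,g)\le 2|g|+1$. The terms \emph{loxodromic} and \emph{WPD} refer to $\Gamma$, and \emph{parabolic} means conjugate into $K$.

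In Facts 3 and 4 the constants are computable from $\delta$ and the bound on the relators.

\fact{3} There are $M$ and $\delta'$ such that, if $\operatorname{area}(w)\le\delta|w|$ for all words of area at most $M$, then the presentation is linear with constant $\delta'$.

\medskip
This is the local-to-global principle of Gromov and Papasoglu. Apply the version of \cite[Appendix A]{Oll}, valid for any simply connected complex with bounded faces, to minimal discs over the triangulated presentation on the alphabet $K\cup T$. The two notions of area agree up to a bounded factor and a term linear in the length.

\fact{4} For a linear presentation there is $\rho$ such that, if $g$ is not loxodromic and $m\ge1$, some conjugate $c$ of $g$ has $d(1,c^j)\le\rho$ for $0\le j\le m$ \cite[Theorem 1.4]{BF}.

\fact{5} Let the presentation be linear and $G$ torsion-free. A loxodromic WPD element $g$ lies in a maximal cyclic subgroup $E(g)$, which contains every element conjugating a nontrivial power of $g$ to a power of $g$ \cite[Lemma 6.5, Corollary 6.6]{DGO}. This subgroup is hyperbolically embedded with respect to $K\cup T$ \cite[Section 3]{AMS}. So $G$ has a presentation relative to $E(g)$, on the generators $K\cup T$, with linear isoperimetric function, whose relators have bounded length and involve only finitely many elements of $E(g)$ \cite[Theorem 4.24]{DGO}.

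\begin{lemma}\label{ext}
Let $G$ be torsion-free, with a linear presentation.
\begin{enumerate}
\item[(a)] If $K\le K'$, the same relators give a linear presentation of $G*_KK'$ relative to $K'$. Shortest words are reduced in this amalgam, and lengths of elements of $G$ are unchanged.
\item[(b)] Let $h$ be loxodromic and WPD with $E(h)=\langle h\rangle$, and let $1\ne b\in K$. Adding a letter $z$ and the relator $zhz^{-1}b^{-1}$ gives a linear presentation. The new distance between elements of $G$ is at least their distance with respect to $K\cup T\cup\langle h\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If a word is not reduced in the amalgam, a subword between consecutive letters of $K'\setminus K$ represents an element of $K$. Replacing it by that element costs at most $\delta$ times the number of $T$-letters removed. Continue.

(b) Treat $h^j$ as a letter standing for $z^{-1}b^jz$. The relators of Fact 5 then have bounded area, so a trivial word of length $n$ in $K\cup T\cup\langle h\rangle$ has area $O(n)$. If a word containing $z$ represents an element of $G$, Britton's lemma gives a subword $zUz^{-1}$ with $U=h^j$, or $z^{-1}Uz$ with $U=b^j$, where $U$ is free of $z$. Replace it by the single letter $b^j$ or $h^j$. The cost is proportional to the decrease in length.
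\end{proof}

\section{A model}\label{model}

\subsection{Tiles}
A \emph{tile} is a square whose vertices are alternately black and white. A vertex $v$ with edges $e,e'$ carries a letter $x(e,v,e')=x(e',v,e)^{-1}$, called a \emph{corner}. Reading the corners around the tile, and a fixed letter $t$ along each edge from black to white, gives the \emph{tile relator} $x_1tx_2t^{-1}x_3tx_4t^{-1}$.

A \emph{patch} is a bipartite quadrangulation whose faces are identified with distinct tiles, preserving colours. We use two kinds. The first is a \emph{cube}. The second is a \emph{disc for} a word
\begin{equation}\label{R}
R=a_1ta_2t^{-1}\cdots a_mt^{-1}\qquad(m\ge4\text{ even}).
\end{equation}
Its boundary is a cycle $\omega_1,\dots,\omega_m$ with $\omega_1$ black. It has faces $\omega_i\alpha_i\gamma_i\beta_i$ and $\omega_i\beta_i\alpha_{i+1}\omega_{i+1}$, and the remaining $3m$-gon is filled by a ring of $3m$ squares surrounding one row of squares. Interior vertices have degree $3$ or $4$, and each $\omega_i$ lies in three faces. A path of interior edges joining two boundary vertices has length at least $3$.

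The \emph{vertex relators} of a patch say that the product of the corners around an interior vertex is $1$, and that their product at $\omega_i$, from the incoming boundary edge to the outgoing one, is $a_i$. Equivalently,
\begin{equation}\label{p}
x(e,v,e')=p(e,v)^{-1}p(e',v)
\end{equation}
for some elements $p(e,v)$, with $p(\mathrm{out},\omega_i)=p(\mathrm{in},\omega_i)a_i$. Give an edge $e$ from a black $v$ to a white $v'$ the \emph{label} $p(e,v)\,t\,p(e,v')^{-1}$. The tile relators are then conjugate to the labels of the faces, and $R$ to the label of the boundary. Hence:

\begin{observation}\label{derive}
Given the vertex relators, five tile relators of a cube imply the sixth, and the tile relators of a disc for $R$ imply $R=1$.
\end{observation}

Start with $n_0$ \emph{base tiles}. Let $\cA$ be the set of their corners, and fix $a\in\cA$. We add cubes one at a time, each having five old tiles and one new tile as faces. Call a tile \emph{available} if it has served fewer than six times as an old face. Before the $j$-th step at least $(n_0+j)/6$ tiles are available, and the incidence graph of tiles and cubes has valence at most $7$. Let $r_j$ be the largest integer with $24\cdot8^{r_j}<n_0+j$. We can then choose, computably, five available tiles at mutual distance greater than $r_j$, one of them being the oldest available tile.

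Every tile thus lies in six or seven cubes, which can be computed. A cycle in the incidence graph whose last cube is the $j$-th is longer than $r_j$. We take $n_0$ so large that $r_1\ge20$, and fix it in Lemma \ref{start}. The vertex relators of the cubes express every corner as a word in $\cA$.

Now take finitely many discs, with all $a_i\in\cA^{\pm1}\cup\{1\}$, whose tiles are at distance at least $20$ from one another and from the base tiles. Let $A$ be the group generated by all the corners, subject to the vertex relators of all the cubes and of these discs.

\begin{lemma}\label{A}
The group $A$ is torsion-free and $a\neq1$. With absolute constants, its presentation satisfies a linear isoperimetric inequality, and for $k\ne1$ the length of $k^m$ in the corners is at least a constant times $|m|$.
\end{lemma}

\begin{proof}
The relators have length $3$ or $4$. Consider the link of the vertex of the presentation complex. A reduced path of edges coming from cubes follows a path without backtracking, twice as long, in the incidence graph. An edge coming from a disc has an endpoint belonging to a corner of a tile of that disc, and no other disc edge has this endpoint. A cycle through it must therefore continue along cube edges until it reaches a base tile or a tile of a disc. So the link has girth at least $10$.

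With regular Euclidean cells the universal cover is CAT(0), and Gauss--Bonnet gives the isoperimetric inequality. The action is free and there are only two shapes of cells. So all displacements, and hence all translation lengths, are bounded below by an absolute constant.
\end{proof}

\subsection{The machine}
Let $\Pi$ be a program which prints reduced words in $\cA$, at most one at each step, and of length at most $n$ at step $n$. Let $F_1$ be free on a copy of $\cA$ and two more letters $\xi,\eta$, and let $\psi:F_1\to F(\cA)$ kill $\xi$ and $\eta$. Let $H_\Pi$ be the quotient of $F_1$ by the words
$$r\,\xi\eta^{m+1}\xi\eta^{m+2}\cdots\xi\eta^{2m},\qquad r\text{ printed at step }n,\quad m=100\cdot3^n.$$
This is a $C'(1/6)$ presentation with a decidable set of relators, so the word problem is solvable, uniformly in $\Pi$.

The Higman--Neumann--Neumann construction \cite[Theorem IV.3.1]{LS} embeds $\bigoplus_\Pi H_\Pi$ computably in a finitely generated group. By Britton's lemma, the word problem and membership in the direct sum are solvable there. A finitely generated group with solvable word problem embeds quasi-isometrically in a finitely presented group with solvable word problem \cite[Theorem A]{Wag}. We thus obtain a single finitely presented group $Q$ in which the word problem and membership in $H_\Pi$ are solvable, uniformly in $\Pi$.

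Write $Q$ as a quotient of a finitely generated free group $F$ whose basis includes that of $F_1$, with $F_1$ mapping onto $H_\Pi$ in the given way. Let $F(Q)$ be free on letters $\theta_q$, $q\in Q$, and put
$$Z=F(Q)\rtimes(F\times F),\qquad (f,f')\,\theta_q\,(f,f')^{-1}=\theta_{fqf'^{-1}}.$$
This is the HNN extension of $F\times F$ in which $\theta=\theta_1$ centralizes the fibre product over $Q$. The fibre product is finitely generated, so $Z$ is finitely presented. It is torsion-free, with solvable word problem. For $k\ne1$ the length of $k^m$ is at least $|m|$: project to $F\times F$, or else count the letters $\theta$.

Identify $F_1$ with $F_1\times1$ and let $L=\langle F_1,\theta F_1\theta^{-1}\rangle$. Its elements are the products $wf$, where $f\in F_1$ and $w$ is a product of elements $\theta_q\theta_{q'}^{-1}$ with $q,q'\in H_\Pi$. So membership in $L$ is decidable.

Suppose that every word printed by $\Pi$ is trivial in $A$. Then $\psi$ induces a map $H_\Pi\to A$. The rules $f\mapsto\psi(f)$ and $\theta_q\theta_{q'}^{-1}\mapsto\psi(q)\psi(q')^{-1}$ define a homomorphism $\varphi:L\to A$ which kills $\theta F_1\theta^{-1}$, and we can form the HNN extension
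$$K_{\rm mach}=\langle Z\times A,\ \sigma\mid \sigma l\sigma^{-1}=l\varphi(l),\ l\in L\rangle .$$
The \emph{machine relations} are the following finitely many relations: those of $Z$; the commutation of $\cA$ with the generators of $Z$; and, for the generators $f$ of $F_1$, the relations $\sigma f\sigma^{-1}=f\psi(f)$ and $[\sigma,\theta f\theta^{-1}]=1$.

\begin{observation}\label{rope}
The machine relations imply that every word printed by $\Pi$ is trivial.
\end{observation}

Indeed, a relator $f$ of $H_\Pi$ commutes with $\theta$, and so $f\psi(f)=\sigma f\sigma^{-1}=f$.

\subsection{States}
Fix a finite alphabet $X$, to be specified in Section \ref{words}, and a program $\Pi$. Let $B_j=\langle\lambda_j,\iota_j\mid\iota_j\lambda_j\iota_j^{-1}=\lambda_j^{-1}\rangle$. A \emph{state} $s$ consists of the following finite data:
\begin{itemize}
\item a list of discs as above, defining $A$;
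\item words $k_1,\dots,k_r$, defining groups
$$K_0=K_{\rm mach}*B_1*B_2*\cdots,\qquad K_i=\langle K_{i-1},q_i\mid q_ik_iq_i^{-1}=a\rangle,\qquad K=K_r;$$
\item a finite set $T\supseteq X\cup\{t\}$ and a finite set $\cR\subset K*F(T)$.
\end{itemize}
Its group $G=G_s$ is $K*F(T)$ modulo $\cR$ and all the tile relators. The state is \emph{honest} if every word printed by $\Pi$ is trivial in $A$. It is \emph{regular} if it is honest, each $k_i\ne1$ in $K_{i-1}$, and:
\begin{enumerate}
\item[(R1)] the presentation of $G$ is linear;
\item[(R2)] no word $t^{\epsilon}z_1t^{-\epsilon}z_2t^{\epsilon}\cdots t^{\pm1}$, with $z_i\in Z\setminus\{1\}$ and with between $1$ and $100$ letters $t^{\pm1}$, represents an element of $K$;
\item[(R3)] $G$ is torsion-free.
\end{enumerate}

\section{Attaching a graph to a group}\label{attach}

Let $G\ge K\ge Z$ and $t$ satisfy (R1)--(R3). Let $\Theta$ be a simple bipartite graph, with \emph{round} and \emph{flat} vertices. We call its edges \emph{legs}. Each leg $\nu$ carries an element $g_\nu\in G$. With at most one exception, the \emph{special} vertex, which has finitely many legs, every flat vertex is \emph{ordinary}: it has two legs, carrying $1$ and $t$. We assume that every cycle contains at least three ordinary vertices. Put
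$$K^+=\langle K,p_\nu\mid[p_\nu,Z]=1\rangle,\qquad G_1=G*_KK^+=\langle G,p_\nu\mid[p_\nu,Z]=1\rangle .$$
Label the leg $\nu$, from its flat end to its round end, by $g_\nu p_\nu^{-1}$. Let $G^+$ be $G_1$ modulo the labels of closed paths. Lengths in $G^+$ are taken relative to $K^+$.

\begin{proposition}\label{graph}
\leavevmode
\begin{enumerate}
\item $G$ and $K^+$ embed in $G^+$, and $G\cap K^+=K$.
\item $G^+$ is torsion-free.
\item A subgroup $\Z^2\le G^+$ is conjugate into $G$, or has a nontrivial element conjugate into $K^+$.
\item If $g$ and $y^{-1}gy$ lie in $G$ but $y\notin G$, then $g$ is conjugate into $K^+$.
\item There is $C$ such that $|g|_G\le C(|g|_{G^+}+1)$ for $g\in G$. Moreover, if $gy'=yg'$ with $g,g'\in G$ and $y\notin G$, then $|g|_G\le C(|y|+|y'|+1)$.
\item Let $G^+$ be presented over $K^+$ by the relators of $G$ and some others. If the label of each closed path has area at most a constant times its length, the presentation is linear.
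\end{enumerate}
\end{proposition}

\begin{proof}
Take aspherical complexes $Y_G$ and $Y_Z$, and attach to $Y_G$ a tube $Y_Z\times[0,1]$ for each leg. The result $Y_1$ is aspherical, with fundamental group $G_1$. The labels define a map $\Theta\to Y_1$. Coning off each component of $\Theta$ gives a space $Y$ with fundamental group $G^+$.

\emph{Pictures.} Let $\Sigma$ be a compact orientable surface, and consider a map $(\Sigma,\partial\Sigma)\to(Y,Y_G)$ in general position. The preimages of the cones are \emph{nodes}; their boundaries map to closed paths in $\Theta$. The preimages of the middle sections of the tubes are circles and \emph{arcs}, one arc issuing from each leg on the boundary of a node. An arc reads an element of $Z$, its \emph{twist}. The remaining \emph{faces} map to $Y_G$.

Since the cones are contractible, we can make every node a disc with nontrivial cyclically reduced boundary, without increasing the total length of the node boundaries. Minimize this total length in the homotopy class relative to $\partial\Sigma$, and remove circles which bound disc faces. Every arc between nodes now has nontrivial twist. Otherwise it could be absorbed into the nodes, lowering the total length.

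Between consecutive arcs at a node there is an \emph{angle}, which lies at a vertex of $\Theta$. An arc has a round side and a flat side, so consecutive angles of a face lie at the same vertex. Give weight $w=1/100$ to angles at ordinary vertices and $w=1/2$ to all others. There are twice as many angles as arcs, so
\begin{equation}\label{GB}
\chi(\Sigma)=\sum_{\rm nodes}\Big(1-\sum(\tfrac12-w)\Big)+\sum_{\rm faces}\Big(\chi-\sum w\Big).
\end{equation}
A disc face at a round or special vertex has at least two angles, because the node boundaries are reduced. A disc face at an ordinary vertex has more than $100$, by (R2). So if there is a node, no face makes a positive contribution.

A node with $N$ ordinary angles has $N\ge3$, and so contributes at most $-N/7$. Its boundary has length at most $3N$, since it meets three ordinary vertices between successive visits to the special one. Hence if $\chi(\Sigma)\ge0$ there are no nodes, and the map is homotopic into $Y_1$.

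For the disc, this shows that $G$ embeds. For the torus and the annulus, it shows that the situations of (3) and (4) lift to $G_1$. There the conclusions follow from the action on the Bass--Serre tree, whose edge groups are conjugates of $Z$. For the sphere, it shows that $\pi_2(Y)=0$. Collapse the contractible copies of $\widetilde Y_G$ and $\widetilde Y_Z$ in $\widetilde Y$. We get a contractible $2$-complex on which $G^+$ acts with stabilizers conjugate into $G$. By Smith theory an element of prime order would fix a point. This proves (2).

\emph{Relations with letters from $K^+$.} Consider a relation in $G^+$ in which $n\ge1$ elements of $G$ alternate with $n$ Britton-reduced words of $K^+$, each beginning and ending with a letter $p_\nu^{\pm1}$. Take a disc picture for it with least total length. By the injectivity of $G$ we can clear the inside of any closed curve in a face, so all faces are discs.

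Cap the disc off to a sphere, and turn the $n$ words of $K^+$ into \emph{outer nodes}, whose angles have weight $1/2$. The faces adjacent to the $n$ elements of $G$ merge with the cap into one face, which contributes at most $1-n/2$ to \eqref{GB}. Each outer node contributes $1$.

No other face makes a positive contribution. This is clear if it has two outer angles, and was shown above if it has none. If it has exactly one, then it has some other angle, as the words are reduced. Its other angles all lie at one vertex of $\Theta$, and if that vertex is ordinary there are more than $100$ of them, by (R2). Therefore
$$\sum_{\text{inner nodes}}N/7\le n/2-1 .$$
So $n\neq1$, which proves (1), and the inner nodes have total length at most $11n$.

If the relation is a word $U$, then $n\le|U|+1$. The faces are relations in $G$ with $O(|U|)$ letters of $T$ in all. Together with (1), this gives (6).

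For (5), use the relation $gy'g'^{-1}y^{-1}$, with $y,y'$ written as shortest words. Here $n=O(|y|+|y'|+1)$. The side $g$ lies on a single face. If $g'$ lies on the same face, then $y\in G$. Otherwise the rest of the boundary of that face expresses $g$ in $G$ with $O(|y|+|y'|+1)$ letters of $T$. The first assertion is the same argument without $g'$.
\end{proof}

\section{Limits of states}\label{limits}

We need to know that sufficiently late tiles can be used without harm, and that a suitable state can be recognized by a finite computation. Nonstandard models of arithmetic serve both purposes.

Our groups have recursive presentations, so our statements about them are arithmetical. Let $\Phi$ be the conjunction of the finitely many general facts which we apply inside a model, each stated with computable constants. These are:
\begin{itemize}
\item Facts 3 and 4, and van Kampen's lemma with its bound on the lengths of conjugators;
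\item the results of Section \ref{model}, including the correctness of its algorithms;
\item the normal form theorems for free products and HNN extensions;
\item the basic geometry of quasi-geodesics and projections in hyperbolic graphs;
\item Lemmas \ref{dich} and \ref{lambda} below.
\end{itemize}
The proofs of these facts use no models other than ultrapowers of $\mathbf N$, so $\Phi$ is a true sentence. Let $\cM$ be a model of Peano arithmetic PA and $\Phi$. A computable function has its usual values on standard arguments in $\cM$.

A \emph{column} consists of four cubes, stacked along opposite faces. Choose a vertical line in it, from a black vertex $v$ at the bottom to $v'$ at the top, with label $U$. Choose edges $e\ni v$ and $e'\ni v'$ in the bottom and top faces. By \eqref{p}, $W=p(e,v)^{-1}U\,p(e',v')$ is a word in $A$ and $tAt^{-1}$. Every tile is the bottom of a column.

Let $s$ be a standard regular state, with groups $A,K,G$. We consider a state $s'$ of $\cM$ of one of three kinds.
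\begin{enumerate}
\item[(I)] $s'=s$, and $\cM$ satisfies ``$s$ is honest''.
\item[(II)] $\cM$ is an ultrapower, and $s'$ is $s$ with one more relator $y=W$. Here $y\in G$, and $W$ comes from a column of nonstandard cubes.
\item[(III)] $\cM$ is an ultrapower, and $s'$ is $s$ with one more disc, for a standard word $R$ which is trivial in $G$. Its tiles are nonstandard and at nonstandard mutual distances.
\end{enumerate}
In each case $s'$ is honest in $\cM$. Write $Z^*,A^*,K^*,G^*$ for the groups of $s'$ computed in $\cM$. Let $\widehat G$ be the quotient of the ordinary free product $K^**F(T)$ by all the relators of $s'$.

\begin{lemma}\label{hat}
Statements {\rm(1)--(5)} of Proposition \ref{graph} hold with $\widehat G,K^*$ in place of $G^+,K^+$. The presentation of $\widehat G$ is linear, and {\rm(R2)} holds for $\widehat G,K^*,Z^*$. The subgroup $K$ is malnormal in $G$.
\end{lemma}

\begin{proof}
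\emph{The graph.} A standard tile lies only in standard cubes, and no cycle of standard length in the incidence graph meets a nonstandard cube. Glue the nonstandard tiles together as the nonstandard patches prescribe. Each component of the resulting square complex is built from a \emph{root} (the column, the disc, or a single tile) by attaching cubes along single faces. Its $1$-skeleton is simple and bipartite, and attaching a cube creates no short cuts.

Mark the edges $e,e'$ in case (II), and the boundary edges of the disc in case (III). To form $\Theta$, declare the vertices round, and subdivide each unmarked edge by an ordinary vertex, with $1$ on the black side and $t$ on the white. Replace all the marked edges by one special vertex, joined to their endpoints. Its legs carry $1,t,y,yt$ at the black and white ends of $e$ and $e'$. In case (III) its leg to $\omega_i$ carries the prefix of $R$ preceding $a_i$. A path of unmarked edges between distinct endpoints of marked edges has length at least $3$, so $\Theta$ satisfies the assumption of Section \ref{attach}.

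Take each $p(e,v)$ to be the corresponding letter $p_\nu$, except that $p(\mathrm{out},\omega_i)=p_\nu a_i$. Let $D$ be the free group generated by the elements $p_\nu^{-1}p_{\nu'}$, for legs with a common round end.

\emph{The group $K^*$.} By Lemma \ref{A}, a word of standard length which is trivial in $A^*$ has standard area. At each vertex of the square complex, the vertex relators fill in a simply connected complex of corners. So \eqref{p} identifies the subgroup of $A^*$ generated, in the ordinary sense, by all the corners with $A*D$. The word problem of $Z$ is solvable, so $Z\le Z^*$. Hence $Z^*\times A^*$ contains
$$Z\times(A*D)=(Z\times A)*_Z(Z\times D).$$

We claim that, for each group $J$ in the sequence $Z\times A,K_{\rm mach},K_0,\dots,K_r$:
\begin{itemize}
\item $J^D=J*_Z(Z\times D)$ embeds in $J^*$, and $Z^*\cap J^D=Z$;
\item if $1\ne k\in J$ and $k^m\in J^D$, then $m$ is standard.
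\end{itemize}
For $Z\times A$ the second statement follows from the length estimates of Section \ref{model}. At an HNN step, the associated subgroups computed in $\cM$ meet $J^D$ in the standard associated subgroups. For $L$ and the graph of $\varphi$ this holds because membership in $L$ is decidable. For the cyclic subgroups it is the second statement. So reduced words over $J^D$ stay reduced in $\cM$, which gives the first statement for the next group. For the second, make $k$ cyclically reduced. Either it lies in $J$, or $k^m$ has at least $|m|$ stable letters. The free product step is the same.

\emph{The group $G^+$.} We have $K^D\le K^+$. Choose a leg $\nu_0$ at each round vertex. Sending $p_\nu$ to $p_{\nu_0}^{-1}p_\nu$ retracts $K^+$ onto $K^D$. The relators of $s'$ have coefficients in $K^D$. Modulo the relators of $s$, and up to conjugacy, the new ones are labels of closed paths in $\Theta$; in case (III) this uses $R=1$.

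Conversely, the label of a closed path has linear area. First replace each passage through the special vertex by a bounded path of marked edges, using in case (II) an extra edge from $v$ to $v'$ labelled $p(e,v)\,y\,p(e',v')^{-1}$. If the path leaves the root, look at an outermost cube which it enters. Remove backtracking and circuits around the outer face, and then push an excursion back into the attaching face. Each move shortens the path at bounded cost. Finally, the root is a fixed finite complex in which every loop is filled by relators.

So the relators of $s'$ give a linear presentation of $G^+$ over $K^+$. Over $K^D$ they present a retract $G^D$ of $G^+$, which inherits all of Proposition \ref{graph}.

\emph{The group $\widehat G$.} We have $\widehat G=G^D*_{K^D}K^*$, and Lemma \ref{ext}(a) gives linearity and the first half of (5). Statements (1)--(4) follow from the action on the tree of this amalgam. In the second half of (5), only $y\notin G^D$ is new. Then the equality $gy'G^D=yG^D$ gives $gy_1'K^D=y_1K^D$, for prefixes $y_1,y_1'\in G^D$ of shortest words for $y,y'$. So $|g|_{G^D}\le|y|+|y'|$, and the first half applies.

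In a word as in (R2), the nonstandard $z_i$ lie outside $K^D$. They cut the word into pieces lying in $G\setminus K$. So the word is reduced in the amalgam and does not lie in $K^*$.

Finally, let $1\ne k\in K$ and $yky^{-1}\in K$ with $y\in G$. In an ultrapower, take $m$ nonstandard. Then $k^m\notin K^D$ and $yk^my^{-1}\in K^*$, so $y\in K^D\cap G=K$.
\end{proof}

By van Kampen's lemma, a word of standard length and standard area in $\cM$ is trivial in $\widehat G$. So Lemma \ref{hat} verifies the hypothesis of Fact 3 inside $\cM$, and (R1) holds there with a standard constant. It follows that $\widehat G$ is the subgroup of $G^*$ consisting of the elements of standard length, and that (R2) holds in $\cM$.

\begin{lemma}\label{dich}
In the group of a regular state, $K$ is malnormal, every element is parabolic or loxodromic, and loxodromic elements are WPD.
\end{lemma}

\begin{proof}
Malnormality has been proved. Use case (I) with an ultrapower.

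Let $g\ne1$ be non-loxodromic, and let $m$ be nonstandard. By Fact 4, a conjugate $c$ of $g$ has $c,c^m\in\widehat G$, and these elements generate $\Z^2$. If this subgroup were conjugate into $G$, we would get $c_0^m=c_1$ with $c_0,c_1\in G$ and $c_0\ne1$. This would hold for infinitely many standard $m$, contrary to (R3). So by (3) and transfer some nontrivial power of $g$ is parabolic, and $\langle g\rangle$ is bounded. Now $g^m\in\widehat G\setminus G$ commutes with $g$. By (4) and transfer, $g$ is parabolic.

Let $g$ be loxodromic. Suppose that infinitely many $y$ satisfy $|y|\le r$ and $|g^{-n}yg^n|\le r$. Then some $y\in\widehat G\setminus G$ does so, and (5) gives $|g^n|\le C(2r+1)$. This fails for large $n$.
\end{proof}

\begin{proposition}\label{reg}
In each of the cases {\rm(I)--(III)}, the state $s'$ is regular in $\cM$.
\end{proposition}

\begin{proof}
Only (R3) remains. Let $c\in G^*$ have prime order $p$ in the sense of $\cM$. By Fact 4 we may assume that all its powers lie in $\widehat G$. Then $p$ is nonstandard, by (2). So $c$ and $c^{\lfloor\sqrt p\rfloor}$ generate $\Z^2$ in the ordinary sense. No nontrivial element of this subgroup is conjugate into $K^*$, which is torsion-free in $\cM$. So by (3) it is conjugate into $G$. But by Lemma \ref{dich} and Fact 5, a subgroup $\Z^2$ of $G$ consists of parabolic elements. This is a contradiction.
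\end{proof}

\begin{lemma}\label{start}
We can choose $n_0$ so that the state $s_0$ with no discs, no $k_i$, $T=X\cup\{t\}$ and $\cR=\emptyset$ is regular whenever it is honest.
\end{lemma}

\begin{proof}
Let $G_A$ be $A*\langle t\rangle$ modulo the tile relators. Take $n_0$ nonstandard in an ultrapower. Then the incidence graph has no cycles of standard length at all. The proofs of Lemma \ref{hat} and Proposition \ref{reg} apply, with $G=\langle t\rangle$, $K=Z=1$ and $K^*=A^*$. They show that $G_A$ is torsion-free and linear relative to $A$, and that $t\notin A$. By transfer the same holds for some standard $n_0$ with $r_1\ge20$. Now $G_{s_0}=(G_A*_AK_0)*F(X)$. We get (R1) from Lemma \ref{ext}(a), and (R2) from $Z\cap A=1$.
\end{proof}

\section{Keeping words geodesic}\label{words}

With $C$ as in \eqref{obvious}, let $X=\{0,1,2,\#\}\times\{1,\dots,C\}$. Fix a computable infinite square-free word in $0,1,2$ (Thue). A \emph{candidate} of length $n$ is a word in $X$ whose first coordinates spell $\#$ followed by the first $n-1$ letters of this word. There are $C^n$ of them. Write $\ell$ for the length of a word, and call a positive word in $X$ \emph{admissible} if it is square-free. If $f$ is a candidate, every subword of $f^\infty$ of length at most $\ell(f)$ is admissible.

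Let $S$ consist of $X$, $\cA$, $t$, $\sigma$ and the generators of $Z$. An \emph{$S$-path} is an edge path in $G$ labelled by letters of $S^{\pm1}$. Let $\gamma_f$ be the line through $1$ labelled $f^\infty$. Let $\cN(f)$ be the set of $S$-words of length at most $\ell(f)$ which are not cyclic permutations of $f^{\pm1}$.

From now on a state also records a finite set of \emph{released} candidates, the others being \emph{live}. It also records a finite set of candidates which are \emph{anchored}, each at some $\lambda_j$. A regular state is \emph{good} if the following hold.
\begin{enumerate}
\item[(W1)] Admissible words label uniform quasi-geodesics in $\Gamma$.
\item[(W2)] An admissible word is the unique shortest $S$-word for the element it represents.
\item[(W3)] There is $\varepsilon\in(0,1]$ such that for all $y,y'\in G$ there is $C_{y,y'}$ with the following property. If $u$ is admissible, every $S$-path from $y$ to $uy'$ which shares no edge with the path $u$ from $1$ has length at least $(1+\varepsilon)\ell(u)-C_{y,y'}$.
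\item[(W4)] A live unanchored candidate $f$ is loxodromic, and $\gamma_f$ is the only bi-infinite $S$-path which $f$ shifts forward by at most $\ell(f)$ steps.
\item[(W5)] A live candidate $f$ anchored at $\lambda_j$ is conjugate to $\lambda_j$, and to no word of $\cN(f)$. No $k_i$ is conjugate to $\lambda_j$ in $K_{i-1}$.
\end{enumerate}
The state $s_0$ is good whenever it is honest, since the $X$-edges separate the Cayley graph of a free product with $F(X)$.

\begin{lemma}\label{lambda}
Suppose that no $k_i$ is conjugate to $\lambda=\lambda_j$ in $K_{i-1}$. Then, in each $K_i$, the element $\lambda$ is not a proper power and is not conjugate into $\langle a\rangle$. An element of $K_{i-1}$ which is conjugate to $\lambda$ in $K_i$ is conjugate to it in $K_{i-1}$.
\end{lemma}

\begin{proof}
The first assertion is clear in $K_0$. Suppose that it holds in $K_{i-1}$. Since $\lambda$ is conjugate to $\lambda^{-1}$, it is not conjugate into $\langle k_i\rangle$ there. So it fixes just one vertex of the tree of $K_i$, which gives both assertions.
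\end{proof}

Condition (W4) implies that the centralizer of $f$ is $\langle f\rangle$, and that no word of $\cN(f)$ is conjugate to $f^{\pm1}$. Together with (W5), Lemma \ref{lambda} and malnormality, this gives:

\begin{observation}\label{live}
In the group of a good state, $a$ and the live candidates have infinite order. A live candidate $f$ is not a proper power, and is not conjugate to any word of $\cN(f)$.
\end{observation}

For a quasi-geodesic $\gamma$ and a path $\beta$, let $\Delta_\gamma(\beta)$ be the number of steps of $\gamma$ between the nearest-point projections of the two ends of $\beta$.

\begin{proposition}\label{good}
If $s$ is good then, in each of the cases {\rm(I)--(III)}, the state $s'$ is good in $\cM$.
\end{proposition}

\begin{proof}
By statement (5) of Lemma \ref{hat}, $G$ is undistorted in $G^*$. Local quasi-geodesics are quasi-geodesics. So there is a standard $\ell_*$ such that every path $\gamma$ whose subwords of length at most $\ell_*$ are admissible is a quasi-geodesic, with standard constants. This gives (W1). For the same reason, loxodromic elements of $G$ are loxodromic in $G^*$.

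\emph{Tracking.} Let $\gamma$ be such a path, and let $\beta$ be an $S$-path of standard length. Join the ends of $\beta$ by a geodesic of its coset of $G$. This is a quasi-geodesic in $G^*$. If $\Delta_\gamma(\beta)$ is large, it runs alongside a long piece of $\gamma$. By (5), the two then lie in the same coset of $G$. So there is a standard $C_0$ such that, if $\Delta_\gamma(\beta)>C_0$, the initial vertex of $\beta$ differs from its projection by an element of $G$.

Call $\beta$ \emph{fast} if it has length $2C_0$ and $\Delta_\gamma(\beta)>C_0$. The elements just obtained from all fast paths, and all $\gamma$, form a definable set of standard elements. By overspill it is a finite set $\Omega\subset G$.

Now suppose that all subwords of $\gamma$ of standard length are admissible, and that $\beta$ shares no edge with $\gamma$. Let $\beta$ have standard length $\ell_1$, a multiple of $2C_0$, and cut it into pieces of length $2C_0$. Between the initial vertices of the first and last fast pieces apply (W3) in $G$, with $y,y'\in\Omega$. Elsewhere the projection moves at most half as fast as $\beta$, except on one piece. So $\Delta_\gamma(\beta)\le\ell_1/(1+\varepsilon)+C_1$, where $C_1$ is standard and independent of $\ell_1$. Fix $\ell_1$ large, and cut an arbitrary path into pieces of that length. We obtain a standard $C_2$ such that
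\begin{equation}\label{slow}
\Delta_\gamma(\beta)\le\frac{\ell(\beta)}{1+\varepsilon/2}+C_2
\end{equation}
for all $S$-paths $\beta$ of $\cM$ which share no edge with $\gamma$. Projection is coarsely Lipschitz, so this gives (W3).

Next, any $S$-path joining two vertices of $\gamma$ is longer than the segment of $\gamma$ between them, unless it is that segment. To see this, cut it at its visits to $\gamma$, and consider a piece which is not an edge of $\gamma$. If the piece and the segment it spans both have standard length, use (W2) in $G$. If the segment has nonstandard length, use \eqref{slow}. The remaining case is trivial. This gives (W2).

\emph{Condition {\rm(W4)}.} Let $f$ shift an $S$-path $\beta$ forward by at most $\ell(f)$ steps. If $f$ is nonstandard, the above applies to $\gamma_f$, so $f$ is loxodromic. Applying \eqref{slow} to many periods, we see that $\beta$ meets $\gamma_f$. By the last paragraph, $\beta=\gamma_f$.

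If $f$ is standard, it is loxodromic in $G^*$, and $\beta$ lies at standard distance from $\gamma_f$. So $\beta$ has a vertex $y\in\widehat G$, and $y^{-1}fy$ is a standard $S$-word. By (4), $y\in G$, and (W4) for $s$ applies.

\emph{Condition {\rm(W5)}.} We claim that a standard $k\in K_i$ which is conjugate to $\lambda_j$ in $K_i^*$ is conjugate to it in $K_i$. This also shows that the hypothesis of Lemma \ref{lambda} persists in $\cM$. Argue by induction on $i$, making $k$ cyclically reduced. It stays so in $\cM$, and therefore has no stable letter. Lemma \ref{lambda} in $\cM$ then lets us descend. In the free product $K_0$ the claim is clear.

Now let $w\in\cN(f)$ be conjugate to $\lambda_j$ in $G^*$. Then $w$ is not loxodromic in $G$, so it is conjugate in $G$ to some $k\in K$. By malnormality in $\cM$ and the claim, $k$ is conjugate to $\lambda_j$ in $K$. This contradicts (W5) for $s$.
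\end{proof}

Taking an ultrapower in case (I), we see that \eqref{slow} holds for admissible $\gamma$ in every good state.

\begin{lemma}\label{overlap}
Let $h$ be loxodromic in the group of a good state. The projections of the cosets $g\langle h\rangle$ to admissible paths have uniformly bounded diameter.
\end{lemma}

\begin{proof}
Otherwise there are arbitrarily long admissible paths $\alpha$ whose vertices are moved a bounded distance by a conjugate $h'$ of $h$. By \eqref{slow}, every subpath of $\alpha$ of a certain fixed length shares an edge with its image under $h'$. So $\alpha$ and $h'\alpha$ meet near both ends, and by (W2) they coincide in between. The shift is bounded, and it is nonzero since $h'\ne1$. Hence $\alpha$ contains a square, a contradiction.
\end{proof}

\begin{proposition}\label{progress}
Let $s$ be good and $g\in G_s$. By adding words $k_i$, letters, relators and anchors we can reach a good state in which $WgW^{-1}$ is $1$, $a$, or a live candidate, for some word $W$ in $A$ and $tAt^{-1}$.
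\end{proposition}

\begin{proof}
We use two moves, each of which embeds $G$ in a larger group $G'$.

\emph{Move 1.} Given $1\ne k\in K$ which is not conjugate in $K$ to the anchor of a live candidate, append $k$ to the list $k_1,\dots,k_r$. Then $G'=G*_KK'$.

\emph{Move 2.} Given a loxodromic $h$ with $E(h)=\langle h\rangle$, add a letter $z$ and a relator $zhz^{-1}=b$. If no live unanchored candidate is conjugate into $\langle h\rangle$, take $b=a$. Otherwise, by (W4), there is just one such candidate $f$, and after conjugating and inverting we may take $h=f$. In this case choose $j$ such that $B_j$ is not mentioned in $s$, take $b=\lambda_j$, and anchor $f$ there.

The new state is regular, by Lemmas \ref{ext} and \ref{dich}. Condition (W2) is unchanged, and so is (W1) under Move 1. Under Move 2, Lemma \ref{overlap} shows that projection to an admissible path is coarsely Lipschitz with respect to $K\cup T\cup\langle h\rangle$. So (W1) follows from Lemma \ref{ext}(b).

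The group $G'$ acts on a tree, with vertex group $G$ and with edge groups which are bounded in the new metric. In (W3), an $S$-path from $y$ to $uy'$ gives $yG=uy'G$. If $y\in G$, the old condition applies. Otherwise compare the first edges of the geodesics in the tree from $G$ to $yG$ and to $y'G$. We find that $u$ lies in a bounded set depending only on $y$ and $y'$. By (W1), $\ell(u)$ is bounded, and (W3) follows.

A candidate $f$ which is still live and unanchored is not conjugate in $G$ into an edge group. So it fixes only the vertex $G$. Hence it is not parabolic in $G'$, and every $S$-path which it shifts lies in $G$. This gives (W4).

Consider (W5) for an old anchor $\lambda$. Under Move 1, loxodromic elements of $G$ stay loxodromic, and parabolic ones are dealt with by malnormality and Lemma \ref{lambda}. Under Move 2, $\lambda$ is not conjugate in $G$ into $\langle h\rangle$ or $\langle b\rangle$, so its class in $G'$ meets $G$ in its old class.

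Consider finally the new anchor $\lambda_j$ of $f$. The group $B_j$ is a free factor of $G$, with $S$ and the $k_i$ in the complementary factor. Distinct powers of $f$ are not conjugate in $G$, and $\lambda_j^m$ is conjugate there only to the powers $\lambda_j^{\pm m}$. So an $S$-word which is conjugate to $\lambda_j$ in $G'$ is conjugate to $f^{\pm1}$ in $G$, and does not lie in $\cN(f)$.

Thus both moves preserve goodness. If $g$ is loxodromic, Move 2 applied to a generator of $E(g)$ makes it parabolic. If $g\ne1$ is parabolic and is not conjugate to a live candidate, Move 1 makes it conjugate to $a$. Let $y$ be the conjugating element. By case (II) of Proposition \ref{good} and transfer, some standard relator $y=W$ keeps the state good.
\end{proof}

\section{The construction}\label{final}

Number the candidates of length $n$ as $f_{n,1},f_{n,2},\dots$. Call $f_{n,j}$ \emph{wanted} if $j\le c_n$ and $n\ge2$, or if $j\le c_1-1$ and $n=1$. Let $g_1,g_2,\dots$ be a computable list in which every $S$-word occurs infinitely often.

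\begin{lemma}\label{enough}
Let $P$ be generated by $S$ and normally generated by $\cA$. Suppose that:
\begin{enumerate}
\item[(i)] every element of $P$ is conjugate to $1$, to $a$, or to a wanted candidate;
\item[(ii)] $a$ and the wanted candidates have infinite order;
\item[(iii)] no wanted candidate $f$ is a proper power or is conjugate to a word of $\cN(f)$.
\end{enumerate}
Then $P$ is torsion-free and simple, and its conjugacy growth series is $\sum c_nz^n$.
\end{lemma}

\begin{proof}
The set $\cN(f)$ contains all shorter words, all letters of $\cA$, and all other candidates of the same length. So the classes in (i) are distinct, the class of $f$ has length $\ell(f)$, and that of $a$ has length $1$. This gives the series. By (i) and (ii) there is no torsion. A nontrivial normal subgroup contains a nontrivial square, which is conjugate to $a$. It therefore contains $\cA$, whose nontrivial elements are also conjugate to $a$.
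\end{proof}

Releasing a candidate keeps a state good. Also, by case (II) of Proposition \ref{good}, an honest $s_0$ can be extended to a good state containing, for each $y\in S\setminus\cA$, a relator $y=W_y$ with $W_y$ a word in $\cA$ and $t\cA t^{-1}$.

\begin{proof}[Proof of Theorem \ref{main}{\rm(a)}]
Let $\Pi$ print just the vertex relators of the cubes, rewritten in $\cA$. All states without discs are then honest. Start from a good state containing relators $y=W_y$. At step $i$ release one more unwanted candidate, if any remain, in such a way that all are eventually released. Then apply Proposition \ref{progress} to $g_i$. Let $P$ be the subgroup generated by $S$ in the direct limit.

Conditions (ii) and (iii) follow from Observation \ref{live}. A live candidate conjugate to a word $g$ is no longer than $g$. Since $g$ is treated again after all the unwanted candidates of at most its length have been released, (i) holds.
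\end{proof}

\subsection{A finite presentation}
A \emph{certificate} for a state $s$ is a formal proof that $s$ is good, from PA, $\Phi$, and the statement that $s$ is honest.

\begin{lemma}\label{cert}
An honest state is good if and only if it has a certificate.
\end{lemma}

\begin{proof}
The axioms are true, so whatever they prove is true. Conversely, if $s$ is good, then by case (I) of Proposition \ref{good} it is good in every model of the axioms. Apply G\"odel's completeness theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(b)} and {\rm(c)}]
Necessity was shown in Section \ref{count}. Let $(c_n)$ be upper semicomputable, so that the unwanted candidates can be enumerated. By the recursion theorem there is a program $\Pi$ which behaves as follows, all states being taken with respect to $\Pi$ itself. Throughout its run it prints the vertex relators of the cubes, rewritten in $\cA$. In parallel it goes through stages.

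\emph{Stage $0$.} Search for a state with a certificate, with no discs and no released candidates, which contains a relator $y=W_y$ for each $y\in S\setminus\cA$. Adopt it. Let $P$ be the group generated by $S$, subject to the machine relations, the relators of the base tiles, and these relators $y=W_y$. This is a finite presentation. Using the $W_y$, any $S$-word can be spelled in the form \eqref{R}, with $a_i\in\cA^{\pm1}\cup\{1\}$.

\emph{Stage $i\ge1$.} Search for a state with a certificate such that:
\begin{itemize}
\item it contains the relators $y=W_y$;
\item its released candidates are those found to be unwanted in $i$ steps;
\item its discs are those of the last adopted state, and one more;
\item the new disc is for a spelling of $Wg_iW^{-1}b^{-1}$, where $W$ is an $S$-word and $b$ is $1$, $a$, or a live candidate.
\end{itemize}
Adopt it, and print the vertex relators of the new disc, rewritten in $\cA$.

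\emph{The alarm.} After Stage $0$ the program also enumerates the consequences of the relations of $P$. If at some moment they contradict a statement of Observation \ref{live}, for the live candidates of the last adopted state, it abandons the stages for good.

We claim that every stage is completed. If Stage $0$ is not, then $\Pi$ prints only the relators of the cubes, so $s_0$ is honest. The required state then exists, and has a certificate by Lemma \ref{cert}. This is a contradiction.

Suppose next that there is a last adopted state $s$. Then everything which $\Pi$ ever prints is a relator of the group $A$ of $s$. So $s$ is honest, and hence good. The relations of $P$ hold in $G_s$, so by Observation \ref{live} the alarm never sounds. Release the candidates required at the next stage, and apply Proposition \ref{progress} to $g_i$. We get a good state in which a word $Wg_iW^{-1}b^{-1}$ is trivial. By case (III) of Proposition \ref{good} and transfer, we can add a disc for this word and keep the state good. The resulting state has a certificate, so the search succeeds. This contradiction proves the claim.

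It follows that the alarm never sounds. Wanted candidates are always live, so $P$ satisfies (ii) and (iii).

By Observation \ref{rope}, all the printed vertex relators hold in $P$. By Observation \ref{derive}, so do all the tile relators, and so does the relation $Wg_iW^{-1}=b$ of each stage. Fix a word $g$, and consider a late stage at which it is treated. All unwanted candidates of length at most $\ell(g)$ have been released by then. If $b$ is a candidate of at most that length, it is therefore wanted. It remains to exclude that $b$ is a longer candidate, for which we make one harmless restriction: the search at Stage $i$ accepts a candidate $b$ only if $\ell(b)\le\ell(g_i)$. By Observation \ref{live} the state produced in the proof of the claim meets this requirement, so the claim is unaffected. Thus (i) holds, and Lemma \ref{enough} proves (b).

If $(c_n)$ is computable, the set of wanted candidates is decidable. By enumerating the consequences of the relations we can find, for any word, the unique element of the list in (i) to which it is conjugate. This solves the conjugacy problem and proves (c).
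\end{proof}

\subsection{Some further comments}
The finite presentations come from the recursion theorem and a proof search, and we have no bound on their size. The generating set is part of the construction. For another generating set of the same group, the theorem prescribes the conjugacy growth only up to a linear change of scale.

The necessity argument of Section \ref{count} uses only a recursive presentation. So finitely generated recursively presented groups and finitely presented groups have exactly the same conjugacy growth series.

\end{document}
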